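\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}{Claim}
\newtheorem*{rmk}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Energy-critical polyharmonic NLS]{Scattering for the Defocusing Energy-Critical Polyharmonic Schr\"odinger Equation}
\author{Claude}
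\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B40}
\keywords{polyharmonic Schr\"odinger equation, energy-critical, scattering, local smoothing, interaction Morawetz estimate}

\begin{document}
\begin{abstract}
We prove that every finite energy solution of the defocusing energy-critical Schr\"odinger equation with dispersion $(-\Delta)^m$ is global and scatters. The result holds for all integers $m\ge3$ and all dimensions $d>2m$, with no smallness or symmetry assumption.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $m$ be a positive integer and let $d>2m$. For a complex valued function $u$ on $\R\times\R^d$, consider the equation
\begin{equation}\label{eq:nls}
 i\partial_tu=(-\Delta)^mu+|u|^{q}u,\qquad q=\frac{4m}{d-2m}.
\end{equation}
Its conserved energy is
\[
 E(u)=\int_{\R^d}\frac12|\nabla^mu|^2+\frac1{2^*}|u|^{2^*},\qquad 2^*=q+2=\frac{2d}{d-2m}.
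\]
The equation is called \emph{energy-critical}, because the scaling
\begin{equation}\label{eq:scaling}
 u(t,x)\mapsto\lambda^{(d-2m)/2}u(\lambda^{2m}t,\lambda x)
\end{equation}
preserves both \eqref{eq:nls} and $E$. Write $H=(-\Delta)^m$, $S(t)=e^{-itH}$ and $F(u)=|u|^qu$. A \emph{solution} on an interval $I$ is a function $u\in C(I;\dot H^m)$ which belongs to $L^{2(1+q)}(J\times\R^d)$ for every compact $J\subset I$ and satisfies
\[
 u(t)=S(t-t_0)u(t_0)-i\int_{t_0}^tS(t-s)F(u(s))\,ds,\qquad t,t_0\in I.
\]

Solutions exist locally, but the time of existence given by the local theory depends on the profile of the data and not only on the energy. For large data there are therefore two basic questions.
\begin{enumerate}[label=(Q\arabic*)]
\item Does every solution extend to all of $\R$?
\item Does every solution \emph{scatter}? That is, are there $u_\pm\in\dot H^m$ with
\begin{equation}\label{eq:scatter}
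 \lim_{t\to\pm\infty}\|u(t)-S(t)u_\pm\|_{\dot H^m}=0\,?
\end{equation}
\end{enumerate}

For $m=1$ both answers are affirmative. This is due to Bourgain \cite{B} and Tao \cite{T} for radial data. For general data it is due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} when $d=3$, to Ryckman and Visan \cite{RV} when $d=4$, and to Visan \cite{V} when $d\ge5$. For $m=2$, Pausader treated radial data in all dimensions \cite{P1} and general data for $d=8$ \cite{P2}, and Miao, Xu and Zhao \cite{MXZ} treated general data for $d\ge9$. For higher orders there are global results for energy-subcritical powers, see for instance Dinh \cite{D}. We are not aware of any large data result for \eqref{eq:nls} with $m\ge3$, even in the radial class.

Two difficulties grow with the order. The first is the Morawetz inequality. For $m\le2$ it comes from an explicit computation of a commutator. In general this commutator contains terms of many orders whose signs are not evident, and there is no Galilean invariance to organise its two-particle version. The second difficulty is the mass. The fundamental solution $|x|^{2m-d}$ is square integrable at infinity only if $d>4m$. Thus in the $2m$ dimensions $2m<d\le4m$, linear estimates do not show that a minimal counterexample has finite mass. The non-radial results quoted above all concern $d\ge4m-1$.

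Our main result answers both questions for every $m\ge3$, in every dimension in which the problem is defined.

\begin{thm}\label{thm:main}
Let $m\ge3$ and $d>2m$. For every $u_0\in\dot H^m(\R^d)$ there is a unique global solution $u$ of \eqref{eq:nls} with $u(0)=u_0$. It satisfies
\[
 \int_\R\int_{\R^d}|u|^{\frac{2(d+2m)}{d-2m}}\,dx\,dt\le C(m,d,E(u_0)),
\]
and \eqref{eq:scatter} holds for some $u_\pm\in\dot H^m$. The map $(t,u_0)\mapsto u(t)$ is continuous from $\R\times\dot H^m$ to $\dot H^m$.
\end{thm}

Since the equation can be solved uniquely from $t=\pm\infty$ (Lemma~\ref{lem:local}), we obtain asymptotic completeness.

\begin{cor}
The maps $u_0\mapsto u_+$ and $u_0\mapsto u_-$ are bijections of $\dot H^m(\R^d)$.
\end{cor}

We use the concentration compactness method of Kenig and Merle \cite{KM}, in the form developed by Killip and Visan \cite{KV}, to reduce the theorem to the non-existence of solutions that emit no radiation. The low frequencies of such a solution are estimated by the double Duhamel formula, as in \cite{CKSTT,KV,MXZ}. This gives finite mass when $d>4m$. The rest of the proof has two parts.

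The first part deals with $d\le4m$. A multiplier of the kind used for Morawetz and local smoothing estimates \cite{LS,CS} bounds the time that the solution spends in a ball of radius $R$ in terms of its mass at frequencies $\gtrsim1/R$. On time intervals of length $R^{2m}$, the signs of the lower order terms in the commutator do not matter. Conversely, the double Duhamel formula bounds the mass at frequency $1/R$ by $R^{2m-d}$ times this occupation time. We iterate the two estimates, gaining a power of $R$ each time.

The second part is a two-particle estimate. We replace the usual multiplier $(x-y)/|x-y|$ by $(x-y)\jb{x-y}^{-\sigma}$ with $\sigma$ small. At fixed total momentum the two-particle symbol is an even polynomial in the relative momentum. As a consequence, Hardy's inequality absorbs all the lower order terms. The outcome is weaker than a global spacetime bound, but it saves a power of the time.

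\begin{thm}\label{thm:morawetz}
There is $\kappa=\kappa(m,d)>0$ with the following property. If $u$ is a global solution of \eqref{eq:nls} which belongs to $L^\infty(\R;\dot H^s)$ for every $s\in(0,m]$, then
\[
 \int_{t_0}^{t_0+T}\iint_{|x-y|\le1}|u(t,x)|^{2^*}|u(t,y)|^2\,dx\,dy\,dt\le C_u\,T^{1-\kappa}
\]
for all $t_0\in\R$ and $T\ge1$.
\end{thm}

In the lowest dimension $d=2m+1$ we need both the power saving and the fact that finite mass is not assumed. The tensor product formulation of interaction Morawetz estimates is taken from \cite{CGT}, where it is attributed to Hassell and Tao. Spatially truncated versions for $m=1$ appear in \cite{DM}, and interaction identities for general dispersion relations on the line appear in \cite{IT}.

Section~\ref{sec:frame} proves Theorem~\ref{thm:main} assuming the two estimates just described. They are established in Sections~\ref{sec:smoothing} and~\ref{sec:morawetz}. The local theory and the compactness argument follow known lines, but we need them for general $m$, so we prove them in two appendices.

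\section{A framework of the rigidity argument}\label{sec:frame}
From now on $m\ge3$, and we put
\[
 j=d-2m\ge1 .
\]
Thus $d\ge7$, $q=4m/j$ and $2^*=2d/j$. We write $\jb x=(1+|x|^2)^{1/2}$ and $\jb{f,g}=\int f\bar g$. The letters $K,K',R$ denote dyadic numbers. The operator $P_{\le K}$ has symbol $\varphi(\xi/K)$, where $\varphi$ is smooth and radial, equals $1$ on $B_1$ and is supported in $B_2$. We set $P_K=P_{\le K}-P_{\le K/2}$. Implicit constants may depend on $m$, $d$, on fixed exponents and, outside the appendices, on the solution $u$.

Let $k_K(t,\cdot)$ be the kernel of $S(t)\psi(-i\nabla/K)$, for a fixed $\psi\in C_c^\infty(\R^d\setminus\{0\})$. The Hessian of $|\xi|^{2m}$ is non-degenerate for $\xi\ne0$. Stationary phase, and integration by parts when $K|x|\gg\jb{K^{2m}t}$, give
\begin{equation}\label{eq:kernel}
 |k_K(t,x)|\lesssim K^d\jb{K^{2m}t}^{-d/2}\Big(1+\frac{K|x|}{\jb{K^{2m}t}}\Big)^{-2}.
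\end{equation}
By interpolation with the $L^2$ bound and Bernstein's inequality, for $1\le p\le2\le r\le\infty$,
\begin{equation}\label{eq:disp}
 \|S(t)P_Kf\|_r\lesssim K^{\frac dp-\frac dr}\jb{K^{2m}t}^{-d\min\{\frac1p-\frac12,\frac12-\frac1r\}}\|P_Kf\|_p .
\end{equation}
In particular, by density, $\|S(t)f\|_{2^*}\to0$ as $|t|\to\infty$ for every $f\in\dot H^m$.

By Lemma~\ref{lem:local}, every solution conserves energy and satisfies
\begin{equation}\label{eq:extra}
 \nabla u\in L^{2m}_{\mathrm{loc}}(I;L^{2^*}).
\end{equation}
If a solution is bounded in $L^2$ on an interval, then $u\in L^\infty H^m$ and $\partial_tu\in L^\infty H^{-m}$ there, and so $\|u(t)\|_2$ is constant.

\begin{defn}
A global solution $u$ is \emph{non-radiating} if
\begin{gather}
 \lim_{T\to\pm\infty}\|S(t-T)u(T)\|_{2^*}=0\quad\text{for every }t\in\R,\label{eq:N1}\\
 \lim_{\eta\to0}\ \sup_{t\in\R}\int_{\{|u(t)|\le\eta\}}|u(t,x)|^{2^*}dx=0.\label{eq:N2}
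\end{gather}
\end{defn}

The second condition says that the solution does not spread to arbitrarily large length scales. The following proposition is proved in Appendix~\ref{sec:critical}.

\begin{prop}\label{prop:critical}
If Theorem~\ref{thm:main} is false, then there is a non-zero non-radiating solution.
\end{prop}

For the rest of this section $u$ is a non-radiating solution and $F=F(u)$. We shall deduce $u=0$ from the following two claims.

\begin{claim}\label{cl:low}
There is $\delta>0$ such that $\sup_t\|P_Ku(t)\|_2\lesssim K^\delta$ for $K\le1$.
\end{claim}

\begin{claim}\label{cl:time}
For every $\rho\in(2,2^*)$ there is $c>0$ such that
\[
 \sup_{t_0}\frac1T\int_{t_0}^{t_0+T}\|u(t)\|_\rho\,dt\lesssim T^{-c},\qquad T\ge1.
\]
\end{claim}

\subsection{The double Duhamel formula}
By \eqref{eq:N1}, $S(t-T)P_Ku(T)$ tends to zero uniformly in $x$, and weakly in $L^2$, as $T\to\pm\infty$. Hence, in both senses,
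\begin{equation}\label{eq:duh}
 P_Ku(t)=i\int_t^\infty S(t-s)P_KF(s)\,ds=-i\int_{-\infty}^tS(t-s')P_KF(s')\,ds'.
\end{equation}
Pairing the two expressions, and taking the two weak limits one after the other, we get
\begin{equation}\label{eq:double}
 \|P_Ku(t)\|_2^2\le\int_t^\infty\int_{-\infty}^t\big|\jb{S(s'-s)P_KF(s),P_KF(s')}\big|\,ds'\,ds.
\end{equation}
For $-\frac12\le\gamma\le\frac j2$ define $p(\gamma)\in[1,2)$ by
\[
 \frac1{p(\gamma)}=\frac12+\frac{m+\gamma}d .
\]
Note that $(1+q)p(0)=2^*$ and $p(j/2)=1$. By \eqref{eq:disp}, the integrand in \eqref{eq:double} is at most
\begin{equation}\label{eq:integrand}
 CK^{2(m+\gamma)}\jb{K^{2m}(s-s')}^{-(m+\gamma)}\|P_KF(s)\|_{p(\gamma)}\|P_KF(s')\|_{p(\gamma)}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming the claims]
By Claim~\ref{cl:low} and the energy bound,
\begin{equation}\label{eq:dominated}
 \sup_t\|P_Ku(t)\|_2\lesssim\min\{K^\delta,K^{-m}\}.
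\end{equation}
So $u\in L^\infty H^m$ and its mass is constant. Choose $\gamma>0$ so small that $\rho=(1+q)p(\gamma)$ lies in $(2,2^*)$. Then $\|F(s)\|_{p(\gamma)}\lesssim\|u(s)\|_\rho\lesssim1$. Since $m\ge3$, \eqref{eq:double} and \eqref{eq:integrand} give
\[
 \|P_Ku(t)\|_2^2\le C_K\int_0^\infty\jb\tau^{-2}\|u(t+\tau)\|_\rho\,d\tau .
\]
By Claim~\ref{cl:time}, the average of the left hand side over $t\in[0,T]$ tends to zero as $T\to\infty$, for each $K$. By \eqref{eq:dominated} we may sum over $K$. Thus the mass is zero and $u=0$. Proposition~\ref{prop:critical} now gives the theorem.
\end{proof}

\subsection{A first decay estimate for low frequencies}
This step is a version of the additional decay argument of \cite{KV,MXZ}.

\begin{lem}\label{lem:first}
We have $u\in L^\infty(\R;L^\rho)$ whenever $\max\{2,d/j\}<\rho\le2^*$. If $d>4m$, then Claim~\ref{cl:low} holds. If $d\le4m$, then
\begin{equation}\label{eq:first}
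 F\in L^\infty(\R;L^1)\qquad\text{and}\qquad\sup_t\|P_Ku(t)\|_2\lesssim K^{\frac j2-m}.
\end{equation}
\end{lem}

\begin{proof}
Put $a_K=K^m\sup_t\|P_Ku(t)\|_2$, so that $a_K\lesssim1$. Since $m-\frac12>2$, we can integrate \eqref{eq:integrand} with $\gamma=-\frac12$. This gives $a_K\lesssim K^{-1/2}\|P_KF\|_{L^\infty L^{p(-1/2)}}$. By Bernstein's inequality, for any decomposition $F=\sum_lG_l$ and any $\gamma_l\in[-\frac12,\frac j2]$,
\begin{equation}\label{eq:elliptic}
 a_K\lesssim\sum_lK^{\gamma_l}\|G_l\|_{L^\infty L^{p(\gamma_l)}}.
\end{equation}

Let $\gamma_0=\min\{m,j/2\}$. Write $F=Vu+G$, where $V=|u|^q\mathbf 1_{\{|u|\le\eta\}}$. By \eqref{eq:N2}, the number $\eps=\|V\|_{L^\infty L^{d/2m}}$ tends to zero with $\eta$. Since $(1+q)p(\gamma_0)\le2^*$, we have $\|G\|_{L^\infty L^{p(\gamma_0)}}\le C_\eta$. For $\gamma'\in\{-\frac12,\gamma_0\}$ we have $0\le m-\gamma'\le d/2$, so the inequalities of H\"older and Bernstein give
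\[
 \|VP_{K'}u\|_{p(\gamma')}\lesssim\eps\,(K')^{-\gamma'}a_{K'}.
\]
We use $\gamma'=-\frac12$ for $K'\le K$ and $\gamma'=\gamma_0$ for $K'>K$. Then \eqref{eq:elliptic} becomes
\[
 a_K\le C_\eta K^{\gamma_0}+C\eps\sum_{K'\le K}\Big(\frac{K'}K\Big)^{1/2}a_{K'}+C\eps\sum_{K'>K}\Big(\frac K{K'}\Big)^{\gamma_0}a_{K'}.
\]
Fix $0<\gamma<\gamma_0$. For $\nu>0$ the quantity $A_\nu=\sup_K(K+\nu)^{-\gamma}a_K$ is finite. Using the last inequality for $K\le1$ and $a_K\lesssim1$ for $K>1$, we find $A_\nu\le C_\eta+C_\gamma\eps A_\nu$. Choose $\eta$ so that $C_\gamma\eps\le\frac12$, and let $\nu\to0$. We obtain $a_K\lesssim K^\gamma$. Since
\[
 \|P_Ku\|_\rho\lesssim K^{\frac j2-\frac d\rho}a_K\qquad(\rho\ge2),
\]
the first assertion follows by summation.

If $d>4m$, then $m<j/2$ and
\[
 (1+q)p(m)=\frac{2d(d+2m)}{(d-2m)(d+4m)}\in(2,2^*).
\]
Hence $F\in L^\infty L^{p(m+\delta)}$ for a small $\delta>0$, and \eqref{eq:elliptic} gives $a_K\lesssim K^{m+\delta}$. If $d\le4m$, then $2\le d/j<1+q<2^*$. Hence $F\in L^\infty L^1$, and \eqref{eq:elliptic} gives $a_K\lesssim K^{j/2}$.
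\end{proof}

\begin{rmk}
The sign of the nonlinearity has played no role so far, apart from the bound in $\dot H^m$. For small $K$, the estimate \eqref{eq:first} is attained by the stationary solution $c\jb x^{-j}$ of the focusing equation. Any improvement must use the sign.
\end{rmk}

\subsection{The improvement in dimensions $d\le4m$}
In this subsection $d\le4m$. For $R\ge1$ put $w_R(x)=\jb{x/R}^{-5/4}$ and
\begin{align*}
 \Phi(R)&=\sup_{t_0,x_0}\int_{t_0}^{t_0+R^{2m}}\!\!\int_{\R^d}w_R(x-x_0)|u|^{1+q}\,dx\,dt,\\
 \Psi(R)&=\sup_{t_0}R^{-2m}\int_{t_0}^{t_0+R^{2m}}\!\!\int_{\R^d}|u|^{1+q}\,dx\,dt .
\end{align*}
The quantity $\Phi$ is the occupation time mentioned in the introduction. By \eqref{eq:first}, $\Psi(R)\lesssim1$ and $\Phi(R)\lesssim R^{2m}$.

\begin{lem}\label{lem:occupation}
For $K\le1$ and all $t$,
\[
 \|P_Ku(t)\|_\infty\lesssim K^d\,\Phi(1/K),\qquad\|P_Ku(t)\|_2^2\lesssim K^j\,\Phi(1/K)\Psi(1/K).
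\]
\end{lem}

\begin{proof}
Let $R=1/K$. Since $d\ge7$, \eqref{eq:kernel} implies
\[
 |k_K(\tau,x)|\lesssim K^d\jb{K^{2m}\tau}^{\frac54-\frac d2}w_R(x)\le K^d\jb{K^{2m}\tau}^{-9/4}w_R(x).
\]
Divide $(t,\infty)$ and $(-\infty,t)$ into consecutive intervals of length $R^{2m}$, numbered by $l\ge0$ and $l'\ge0$. Then \eqref{eq:duh} is bounded pointwise by $CK^d\sum_l\jb l^{-9/4}\Phi(R)$. The right hand side of \eqref{eq:double} is bounded by
\[
 CK^d\sum_{l,l'\ge0}\jb{l+l'}^{-9/4}\,\Phi(R)\,R^{2m}\Psi(R).
\]
Both series converge.
\end{proof}

The estimate in the opposite direction is the next lemma, which is proved in Section~\ref{sec:smoothing}.

\begin{lem}\label{lem:smoothing}
For $R\ge1$ let $u_\lo=P_{\le1/R}u$, $u_\hi=u-u_\lo$ and
\[
 \mathcal N(R)=\sup_t\Big(R\|u_\hi\|_{\dot H^{1/2}}^2+R^{2m}\|u_\lo\|_{\dot H^m}^2+R^{2m}\|u_\lo\|_\infty\Big).
\]
Then, uniformly in $t_0$, $x_0$ and $R$,
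\[
 \int_{t_0}^{t_0+R^{2m}}\big\|w_R(\cdot-x_0)^{1/2}u_\hi(t)\big\|_{2^*}^2\,dt\lesssim\mathcal N(R).
\]
\end{lem}

\begin{cor}\label{cor:bootstrap}
If $d<4m$, then $\Phi(R)\lesssim R$. If $d=4m$, then $\Phi(R)\lesssim R^{3/2}$.
\end{cor}

\begin{proof}
Here $q\ge2$. By \eqref{eq:first} and Bernstein's inequality, $\|P_Ku\|_{1+q}\lesssim K^{2m/(1+q)}$. So $\|u_\lo\|_{1+q}^{1+q}\lesssim R^{-2m}$. By H\"older's inequality,
\[
 \int w_R|u_\hi|^{1+q}\le\|w_R^{1/2}u_\hi\|_{2^*}^2\,\|u_\hi\|_\rho^{q-1},\qquad\rho=\frac{(q-1)d}{2m}=\frac{4m-j}{2m}\cdot\frac dj ,
\]
and the same holds for translates of $w_R$. If $d<4m$, then $d/j<\rho<2^*$, so $\|u_\hi\|_\rho\lesssim1$ by Lemma~\ref{lem:first}. If $d=4m$, then $\rho=q=2$, and \eqref{eq:first} gives $\|u_\hi\|_2^2\lesssim1+\log R\lesssim R$. Lemma~\ref{lem:smoothing} therefore yields
\begin{equation}\label{eq:PhiN}
 \Phi(R)\lesssim\begin{cases}1+\mathcal N(R),&d<4m,\\1+R^{1/2}\mathcal N(R),&d=4m.\end{cases}
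\end{equation}

Suppose that $\Phi(R)\lesssim R^\beta$ for all $R\ge1$, with some $\beta\in[1,2m]$. By Lemma~\ref{lem:occupation} and the energy bound,
\[
 \mathcal N(R)\lesssim R+R\sum_{1/R\le K\le1}K^{1+j-\beta}+R^{2m}\sum_{K\le1/R}K^{d-\beta}\lesssim R^{\beta'},
\]
where $\beta'=\max\{1,\beta-j+\frac12\}$. We start from $\beta=2m$. If $d<4m$, then \eqref{eq:PhiN} allows us to replace $\beta$ by $\beta'$, and we reach $\beta=1$ in finitely many steps. If $d=4m$, then $\beta'=1$ at the first step.
\end{proof}

By Lemmas~\ref{lem:first} and~\ref{lem:occupation} and Corollary~\ref{cor:bootstrap}, Claim~\ref{cl:low} holds whenever $d\ge2m+2$. In the remaining dimension we have
\begin{equation}\label{eq:border}
 \sup_t\|P_Ku(t)\|_2^2\lesssim\Psi(1/K)\lesssim1\qquad(d=2m+1,\ K\le1).
\end{equation}

\subsection{The decay in time}
In every dimension we now know that $u\in L^\infty\dot H^s$ for all $s\in(0,m]$. So Theorem~\ref{thm:morawetz} applies, and $u\in L^\infty L^\rho$ for all $\rho\in(2,2^*]$.

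\begin{proof}[Proof of Claim~\ref{cl:time}]
Let $J(t)$ be the inner double integral in Theorem~\ref{thm:morawetz}. Tile $\R^d$ by cubes $Q$ of diameter $1$. H\"older's inequality gives $\|u(t)\|_{L^2(Q)}^{2+2^*}\lesssim J(t)$. Interpolating with $L^{2^*}$, we get $\sup_Q\|u(t)\|_{L^\rho(Q)}\lesssim J(t)^{\theta}$ for some $\theta>0$. Fix $\rho_1\in(2,\rho)$. By Sobolev's inequality on each cube,
\[
 \sum_Q\|u\|_{L^\rho(Q)}^{\rho_1}\lesssim\sum_Q\Big(\|u\|_{L^{\rho_1}(Q)}^{\rho_1}+\|\nabla^mu\|_{L^2(Q)}^{\rho_1}\Big)\lesssim1.
\]
Hence $\|u(t)\|_\rho^\rho\lesssim J(t)^{\theta(\rho-\rho_1)}$. Since $\|u(t)\|_\rho$ is also bounded, $\|u(t)\|_\rho\lesssim J(t)^{c'}$ for some $c'\in(0,1]$. The claim follows from Jensen's inequality and Theorem~\ref{thm:morawetz}.
\end{proof}

Finally let $d=2m+1$. Then $1+q\in(2,2^*)$, so Claim~\ref{cl:time} gives $\Psi(R)\lesssim R^{-c}$ for some $c>0$. With \eqref{eq:border}, this proves Claim~\ref{cl:low} in this dimension as well.

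\section{Local smoothing at large scales}\label{sec:smoothing}
In this section we prove Lemma~\ref{lem:smoothing}. Of the properties obtained above, we only use $F\in L^\infty L^1$. We may assume $t_0=0$ and $x_0=0$, and we write $w=w_R$.

For a real vector field $X$, the operator
\[
 D=X\cdot\nabla+\tfrac12\dv X
\]
is antisymmetric. We take $X(x)=X_1(x/R)$, where $X_1(x)=(2-\jb x^{-1/4})\,x/\jb x$. The matrix $\nabla X_1$ is symmetric, and
\[
 \nabla X_1=\frac{2-\jb x^{-1/4}}{\jb x}\Big(\mathrm{Id}-\frac{x\otimes x}{\jb x^2}\Big)+\frac14\jb x^{-5/4}\frac{x\otimes x}{\jb x^2}\ge\frac14\jb x^{-5/4}\,\mathrm{Id}.
\]
Thus
\begin{equation}\label{eq:X}
 \nabla X\ge\frac w{4R}\,\mathrm{Id},\qquad|\nabla^kX|\lesssim_k(R+|x|)^{-k}\quad(k\ge0).
\end{equation}

\begin{lem}\label{lem:commutator}
There are $c,C>0$, independent of $R$, such that for $f\in H^m$,
\begin{equation}\label{eq:coercive}
 R\jb{[H,D]f,f}\ge c\|w^{1/2}f\|_{2^*}^2-CR^{-2m}\|f\|_2^2.
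\end{equation}
If $g\in\dot H^m$ and $\hat g$ is supported in $\{|\xi|\le2/R\}$, then
\begin{equation}\label{eq:lowcomm}
 \|Dg\|_{\dot H^m}+R^m\|[H,D]g\|_2\le CR^{-1}\|g\|_{\dot H^m}.
\end{equation}
\end{lem}

\begin{proof}
By density we may take $f\in C_c^\infty$. Let $\partial_I$ range over the derivatives $\partial_{i_1}\cdots\partial_{i_m}$. By antisymmetry of $D$,
\[
 \jb{[H,D]f,f}=2\Re\sum_I\jb{\partial_IDf,\partial_If}=2\Re\sum_I\jb{[\partial_I,D]f,\partial_If}.
\]
The terms containing only first derivatives of $X$ add up to
\[
 2m\sum_{k,l}\int\partial_lX_k\ \partial_k\nabla^{m-1}f\cdot\partial_l\nabla^{m-1}\bar f .
\]
The others are bounded by $\int|\nabla^{k+1}X||\nabla^{m-k}f||\nabla^mf|$ with $1\le k\le m$, and here $|\nabla^{k+1}X|\lesssim R^{-k-1}w$. Put $n_k=R^k\|w^{1/2}\nabla^kf\|_2$. By \eqref{eq:X},
\[
 R^{2m+1}\jb{[H,D]f,f}\ge\frac m2n_m^2-Cn_m\sum_{k<m}n_k.
\]
Since $|\nabla w|\lesssim w/R$, integration by parts gives $n_k^2\lesssim n_{k-1}(n_k+n_{k+1})$. By induction, $n_k\le\eps n_m+C_\eps n_0$ for $k<m$ and every $\eps>0$. Also, Sobolev's inequality gives $R^m\|w^{1/2}f\|_{2^*}\lesssim\sum_{k\le m}n_k$. These three estimates prove \eqref{eq:coercive}.

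For \eqref{eq:lowcomm} we use Hardy's inequality
\begin{equation}\label{eq:hardy}
 \big\||x|^{-l}\phi\big\|_2\lesssim\|\nabla^l\phi\|_2,\qquad\phi\in\dot H^l,\quad0\le l\le m<d/2 .
\end{equation}
By \eqref{eq:X},
\[
 |\nabla^mDg|\lesssim\sum_{k=0}^{m+1}\frac{|\nabla^kg|}{(R+|x|)^{m+1-k}},\qquad
 |[H,D]g|\lesssim\sum_{k=0}^{2m}\frac{|\nabla^kg|}{(R+|x|)^{2m+1-k}} .
\]
Apply \eqref{eq:hardy} with $l=m-k$ to the terms with $k<m$. Apply $\|\nabla^kg\|_2\lesssim R^{m-k}\|g\|_{\dot H^m}$ to the others.
\end{proof}

The natural quantity to differentiate is $\Im\jb{Du,u}$. It need not be finite, since we do not yet know that $u\in\dot H^{1/2}$. We therefore remove the part that is quadratic in $u_\lo$, and set
\[
 M(t)=\Im\jb{Du_\hi,u_\hi}+2\Im\jb{Du_\lo,u_\hi}.
\]
The second bracket is the pairing between $\dot H^m$ and $\dot H^{-m}$. Since $u_\hi$ has frequencies at least $1/R$,
\begin{equation}\label{eq:hi}
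 R^{-2m}\|u_\hi\|_{\dot H^{-m}}^2\le\|u_\hi\|_2^2\le R\|u_\hi\|_{\dot H^{1/2}}^2\le\mathcal N(R).
\end{equation}
Multiplication by $X_1$ is bounded on $H^{1/2}$. After scaling, this gives
\[
 |\Im\jb{Du_\hi,u_\hi}|=\Big|\Im\int\overline{u_\hi}\,X\cdot\nabla u_\hi\Big|\lesssim\|u_\hi\|_{\dot H^{1/2}}^2 .
\]
Together with \eqref{eq:lowcomm} and \eqref{eq:hi}, this shows
\begin{equation}\label{eq:Mbound}
 R|M(t)|\lesssim\mathcal N(R).
\end{equation}

Let $F_\lo=P_{\le1/R}F$ and $F_\hi=F-F_\lo$. The equation gives
\begin{align*}
 \frac d{dt}\Im\jb{Du_\hi,u_\hi}&=\jb{[H,D]u_\hi,u_\hi}+2\Re\jb{Du_\hi,F_\hi},\\
 \frac d{dt}\Im\jb{Du_\lo,u_\hi}&=\Re\jb{[H,D]u_\lo,u_\hi}+\Re\jb{Du_\lo,F_\hi}+\Re\jb{Du_\hi,F_\lo}.
\end{align*}
The second identity is justified by \eqref{eq:lowcomm}, since $u_\lo\in C^1\dot H^m$ and $u_\hi\in C^1\dot H^{-m}$. The first is understood in integrated form. To obtain it, apply $P_{\le K}$ to the equation and let $K\to\infty$. The commutator is a bounded form on $H^m$, and the nonlinear term converges by \eqref{eq:extra}, since $F\in L^\infty L^{(2^*)'}$.

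By \eqref{eq:extra} again, for almost every $t$ we may integrate by parts to get
\[
 2\Re\jb{Du,F}=\frac{2m}d\int\dv X\,|u|^{2^*}\ge0 .
\]
This is where the defocusing sign is used. Adding the identities above, we find
\[
 M'(t)\ge\jb{[H,D]u_\hi,u_\hi}+2\Re\jb{[H,D]u_\lo,u_\hi}-2\Re\jb{Du_\lo,F_\lo}.
\]
The last bracket is at most $\|Du_\lo\|_\infty\|F_\lo\|_1\lesssim R^{-1}\|u_\lo\|_\infty$ in absolute value. By Lemma~\ref{lem:commutator} and \eqref{eq:hi},
\[
 RM'(t)\ge c\|w^{1/2}u_\hi\|_{2^*}^2-CR^{-2m}\mathcal N(R).
\]
Integrating over $[0,R^{2m}]$ and using \eqref{eq:Mbound} proves Lemma~\ref{lem:smoothing}.

\section{The interaction Morawetz argument}\label{sec:morawetz}
In this section we prove Theorem~\ref{thm:morawetz}. On $\R^d_x\times\R^d_y$ we use the coordinates $z=x-y$ and $(x+y)/2$, so that $\nabla_z=\frac12(\nabla_x-\nabla_y)$. Put $\mathbf H=H_x+H_y$.

\subsection{The structure of the two-particle symbol}
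Take the Fourier transform in $(x+y)/2$, with dual variable $2\zeta$. Then $\mathbf H$ becomes the operator $h_\zeta(-i\nabla_z)$, where
\[
 h_\zeta(\xi)=|\zeta+\xi|^{2m}+|\zeta-\xi|^{2m}.
\]

\begin{lem}\label{lem:symbol}
We have
\begin{equation}\label{eq:even}
 h_\zeta(\xi)=\sum_{k=0}^m\sum_{|\beta|=2k}c_\beta(\zeta)\xi^\beta,\qquad|c_\beta(\zeta)|\lesssim|\zeta|^{2m-|\beta|},
\end{equation}
and
\begin{equation}\label{eq:monotone}
 \xi\cdot\nabla h_\zeta(\xi)\gtrsim\sum_{k=1}^m|\zeta|^{2m-2k}|\xi|^{2k}.
\end{equation}
\end{lem}

\begin{proof}
The polynomial $h_\zeta(\xi)$ is even in $\xi$ and homogeneous of degree $2m$ in $(\zeta,\xi)$. This gives \eqref{eq:even}. Put $A=\zeta+\xi$, $B=\zeta-\xi$, $a=|A|^{2m-2}$ and $b=|B|^{2m-2}$. Then
\[
 \xi\cdot\nabla h_\zeta=m(A-B)\cdot(aA-bB)=\frac m2(a+b)|A-B|^2+\frac m2(a-b)(|A|^2-|B|^2).
\]
The last term is non-negative. The one before it is comparable to $|\xi|^2(|\xi|+|\zeta|)^{2m-2}$.
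\end{proof}

\subsection{A positive commutator}
For $0<\sigma\le1$ let
\[
 D_0=z\cdot\nabla_z+\frac d2,\qquad g(z)=\jb z^{-\sigma/2},\qquad D_\sigma=gD_0g .
\]

\begin{lem}\label{lem:positive}
If $\sigma=\sigma(m,d)>0$ is small enough, then $\jb{[\mathbf H,D_\sigma]f,f}\ge0$ for every $f\in H^m(\R^{2d})$ which vanishes for large $|z|$.
\end{lem}

\begin{proof}
By Plancherel's theorem and density, it suffices to prove the inequality for $h=h_\zeta(-i\nabla_z)$ and $f\in C_c^\infty(\R^d)$, with $\sigma$ independent of $\zeta$. We have
\[
 [h,D_\sigma]=g\big([h,D_0]+\mathcal E\big)g,\qquad\mathcal E=g^{-1}[h,g]D_0+D_0[h,g]g^{-1}.
\]
Put $\phi=gf$. The symbol of $[h,D_0]$ is $\xi\cdot\nabla h_\zeta$. So by \eqref{eq:monotone},
\[
 \jb{[h,D_0]\phi,\phi}\ge c\sum_{k=1}^m|\zeta|^{2m-2k}\|\nabla^k\phi\|_2^2 .
\]

We estimate $\mathcal E$ term by term, using \eqref{eq:even}. The term $k=0$ commutes with $g$. Let $|\beta|=2k\ge2$. For $\alpha\ne0$ we have $|\partial^\alpha g^{\pm1}|\lesssim_\alpha\sigma g^{\pm1}\jb z^{-|\alpha|}$. Therefore both $g^{-1}[\partial^\beta,g]$ and $[\partial^\beta,g]g^{-1}$ are of the form $\sum_{|\nu|<2k}b_\nu\partial^\nu$, with
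\begin{equation}\label{eq:coeff}
 |\partial^\alpha b_\nu|\lesssim_\alpha\sigma\jb z^{|\nu|-2k-|\alpha|}\quad\text{for all }\alpha.
\end{equation}
Composition with $D_0$ on either side gives an operator $\sum_{|\nu|\le2k}b_\nu\partial^\nu$ whose coefficients again satisfy \eqref{eq:coeff}. In its quadratic form, integrate by parts until at most $k$ derivatives fall on each factor. The result is bounded by
\[
 C\sigma\sum_{0\le l,l'\le k}\int\jb z^{l-k}|\nabla^l\phi|\ \jb z^{l'-k}|\nabla^{l'}\phi|\lesssim\sigma\|\nabla^k\phi\|_2^2,
\]
where we used \eqref{eq:hardy}. Hence
\[
 |\jb{\mathcal E\phi,\phi}|\le C\sigma\sum_{k=1}^m|\zeta|^{2m-2k}\|\nabla^k\phi\|_2^2,
\]
and it suffices to take $C\sigma\le c$.
\end{proof}

\subsection{The power saving}
Fix $\sigma$ as in Lemma~\ref{lem:positive}, and let $u$ be as in Theorem~\ref{thm:morawetz}. The function $U(t,x,y)=u(t,x)u(t,y)$ satisfies
\[
 i\partial_tU=\mathbf HU+\big(|u(x)|^q+|u(y)|^q\big)U .
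\]
Uniformly in time, $|u|^2$ is bounded in $L^{1+\eps}$ for every small $\eps>0$. The functions $|u|^{2^*}$ and $|\nabla^ku|^2$, $1\le k\le m$, are bounded in $L^1$. By Young's convolution inequality, for $T\ge1$,
\begin{equation}\label{eq:tube}
 \sup_t\iint_{|z|\le2T}\Big(\sum_{k=0}^m|\nabla^k_{x,y}U|^2+|u(x)|^{2^*}|u(y)|^2\Big)\,dx\,dy\lesssim T^{\sigma/2}.
\end{equation}

Let $\chi(z)=\varphi(z/T)$ and define
\[
 X(z)=\chi^2\jb z^{-\sigma}z,\qquad D=X\cdot\nabla_z+\tfrac12\dv X=\chi D_\sigma\chi,\qquad M(t)=\Im\jb{DU,U}.
\]
Since $|X|\lesssim T^{1-\sigma}$, \eqref{eq:tube} gives $|M(t)|\lesssim T^{1-\sigma/2}$. In integrated form we have
\begin{equation}\label{eq:Mprime}
 M'(t)=\jb{[\mathbf H,D]U,U}+2\Re\big\langle DU,(|u(x)|^q+|u(y)|^q)U\big\rangle .
\end{equation}
As in Section~\ref{sec:smoothing}, this is obtained by replacing $u$ and $F(u)$ with $P_{\le K}u$ and $P_{\le K}F(u)$, and letting $K\to\infty$. All integrals are taken over $\{|z|\le2T\}$, where $U$ lies in $H^m$. The nonlinear terms converge by \eqref{eq:extra}.

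We first compute the nonlinear term. Note that $2\Re(\bar UDU)=\dv_z(X|U|^2)$ and $\dv_z=\frac12(\dv_x-\dv_y)$. Against $|u(x)|^q$, the part $\dv_y$ integrates to zero. Hence
\begin{align*}
 2\Re\jb{DU,|u(x)|^qU}&=\frac12\iint\Big(\dv X\,|u(x)|^{2^*}+\frac2{2^*}X\cdot\nabla|u|^{2^*}(x)\Big)|u(y)|^2\\
 &=\frac md\iint(\dv X)(x-y)\,|u(x)|^{2^*}|u(y)|^2 .
\end{align*}
By symmetry, the term with $|u(y)|^q$ has the same value. Moreover
\[
 \dv X\ge(d-\sigma)\chi^2\jb z^{-\sigma}-CT^{-\sigma}\mathbf 1_{\{|z|\le2T\}}.
\]

For the linear term, write
\[
 [\mathbf H,D]=\chi[\mathbf H,D_\sigma]\chi+[\mathbf H,\chi]D_\sigma\chi+\chi D_\sigma[\mathbf H,\chi].
\]
The first operator on the right is non-negative by Lemma~\ref{lem:positive}. The other two have order at most $2m$, and their coefficients are functions of $z$ supported in $\{T\le|z|\le2T\}$. Each coefficient contains a derivative of $\chi$, so it is $O(T^{-\sigma})$, and so are all its derivatives. After integration by parts, \eqref{eq:tube} bounds the contribution of these two operators by $CT^{-\sigma/2}$.

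Altogether, \eqref{eq:Mprime} and \eqref{eq:tube} give
\[
 M'(t)\ge c\iint_{|x-y|\le1}|u(x)|^{2^*}|u(y)|^2\,dx\,dy-CT^{-\sigma/2}.
\]
Integration over $[t_0,t_0+T]$ proves Theorem~\ref{thm:morawetz} with $\kappa=\sigma/2$.

\appendix
\section{Local theory}\label{sec:local}
Higher order Strichartz estimates gain derivatives, see \cite{KPV,BKS}. As in \cite{P1}, only one derivative of the nonlinearity is then needed. Differences of solutions are estimated in a critical space with no derivatives, in the spirit of the exotic Strichartz spaces of \cite{TV}. Define
\[
 p=\frac{2d}{d+2},\qquad r=(1+q)p,\qquad a=(1+q)\frac{2m}{m-1},\qquad\frac1b=\frac12-\frac qa .
\]
Then $q/a=(2m-2)/(d+2m)<\frac12$, and
\[
 \frac{2m}a+\frac dr=\frac j2,\qquad\frac{2m}b+\frac dr=\frac j2+1 .
\]
On a time interval $I$ put
\[
 \cX=L^a_tL^r_x,\qquad\cY=L_t^{a/(1+q)}L_x^p,\qquad\cZ=L^{2(1+q)}_{t,x},
\]
and
\begin{align*}
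 \|u\|_{\cS}={}&\|u\|_{L^\infty\dot H^m}+\|u\|_{\cX}+\|u\|_{\cZ}+\|\nabla u\|_{L^bL^r}\\
 &+\|\nabla u\|_{L^{2m}L^{2^*}}+\big\||\nabla|^{2m-1}u\big\|_{L^2L^{p'}} .
\end{align*}
The norms in $\cS$ are invariant under \eqref{eq:scaling}. By H\"older's inequality,
\begin{equation}\label{eq:interp}
 \|u\|_\cX\le\|u\|_{L^\infty L^{2^*}}^{1/m}\|u\|_\cZ^{1-1/m}.
\end{equation}

\begin{lem}\label{lem:strichartz}
Let $t_0$ belong to the closure of $I$ in $[-\infty,\infty]$, and put $\mathcal DG(t)=\int_{t_0}^tS(t-s)G(s)\,ds$. Then
\[
 \|S(t)f\|_\cS\lesssim\|f\|_{\dot H^m},\qquad\|\mathcal DG\|_\cS\lesssim\|\nabla G\|_{L^2L^p},\qquad\|\mathcal DG\|_\cX\lesssim\|G\|_\cY .
\]
\end{lem}

\begin{proof}
At frequency one, $S(t)$ is bounded on $L^2$ and decays like $|t|^{-d/2}$ from $L^1$ to $L^\infty$. The theorem of Keel and Tao \cite{KT} then gives the homogeneous and inhomogeneous Strichartz estimates for all pairs $(\alpha,\rho)$ with $2\le\alpha\le\infty$ and $\frac2\alpha+\frac d\rho=\frac d2$. These include $(2,p')$. By scaling and Bernstein's inequality,
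\[
 K^s\|P_K(S(t)f+\mathcal DG)\|_{L^\alpha L^\rho}\lesssim K^m\|P_Kf\|_2+K\|P_KG\|_{L^2L^p}
\]
whenever $2\le\alpha\le\infty$, $2\le\rho<\infty$, $\frac2\alpha+\frac d\rho\le\frac d2$ and $\frac{2m}\alpha+\frac d\rho=\frac j2+s$. Each norm in $\cS$ is of this type. We sum by the Littlewood--Paley inequality and Minkowski's inequality. This proves the first two estimates.

For our $p$ and $r$, the decay exponent in \eqref{eq:disp} is $1$, and $\frac dp-\frac dr=2m(1-q/a)$. Summing over $K$ gives $\|S(t)f\|_r\lesssim|t|^{q/a-1}\|f\|_p$. The third estimate follows from the Hardy--Littlewood--Sobolev inequality in time.
\end{proof}

\begin{lem}\label{lem:local}
There is $\delta_0=\delta_0(m,d)>0$ such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item Let $t_0$ be as above, $f\in\dot H^m$ and $\|S(t)f\|_{\cX(I)}\le\delta_0$. Then there is a solution of $u=S(t)f-i\mathcal DF(u)$ on $I$ with $\|u\|_\cX\le2\delta_0$ and $\|u\|_\cS\lesssim\|f\|_{\dot H^m}$. Without any smallness, this integral equation has at most one solution in $\cX(I)$.
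\item Every solution belongs to $\cS$ on compact intervals and conserves energy. If $\|u\|_{\cX(I)}\le L$, then $\|u\|_{\cS(I)}\le C(L,E(u))$. A maximal solution with finite $\cX$ norm forward in time is global and scatters forward in time. The same holds backward in time.
\item Let $u$ be a solution on $I\ni t_0$, let $\|\tilde u\|_{\cX(I)}\le L$, and put
\[
 e=\tilde u-S(t-t_0)u(t_0)+i\mathcal DF(\tilde u).
\]
If $\|e\|_{\cX(I)}\le\eps_0(L)$, then $\|u-\tilde u\|_{\cX(I)}\le C(L)\|e\|_{\cX(I)}$.
\item Let $u_n$ and $u$ be solutions on a compact interval $I\ni0$, with $u_n(0)\to u(0)$ in $\dot H^m$. Then $u_n\to u$ in $\cX(I)$, and $u_n(t_n)\to u(t)$ in $\dot H^m$ whenever $t_n\to t$ in $I$.
\end{enumerate}
\end{lem}

\begin{proof}
H\"older's inequality gives
\[
 \|F(u)-F(v)\|_\cY\lesssim(\|u\|_\cX+\|v\|_\cX)^q\|u-v\|_\cX,\qquad
 \|\nabla F(u)\|_{L^2L^p}\lesssim\|u\|_\cX^q\|\nabla u\|_{L^bL^r}.
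\]

(a) The set $\{\|u\|_\cX\le2\delta_0,\ \|u\|_\cS\le C\|f\|_{\dot H^m}\}$ is complete for the metric of $\cX$. By Lemma~\ref{lem:strichartz}, the map $u\mapsto S(t)f-i\mathcal DF(u)$ is a contraction on it. Uniqueness follows from the same difference estimate, applied on successive intervals on which both solutions are small in $\cX$.

(b) By \eqref{eq:interp}, a solution lies in $\cX$ on compact intervals. So it agrees locally with the solution in (a), and it lies in $\cS$ on compact intervals. Put $u_K=P_{\le K}u$ and $F_K=P_{\le K}F(u)$. Then
\[
 \frac d{dt}E(u_K)=-\Im\jb{F(u_K)-F_K,\ Hu_K+F_K}.
\]
On a compact interval, $F(u_K)-F_K\to0$ in $L^2\dot W^{1,p}$ and in $L^2_{t,x}$ as $K\to\infty$. Also $Hu_K$ is bounded in $L^2\dot W^{-1,p'}$ and $F_K$ is bounded in $L^2_{t,x}$. So the energy is conserved.

If $\|u\|_{\cX(I)}\le L$, divide $I$ into $O_L(1)$ intervals on which this norm is small. Lemma~\ref{lem:strichartz} gives the bound in $\cS(I)$. Then $\nabla F(u)\in L^2(I;L^p)$, so $S(-t)u(t)$ converges in $\dot H^m$ at the endpoints of $I$. At a finite endpoint, (a) extends the solution. At an infinite endpoint, this is scattering.

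(c) The difference $v=u-\tilde u$ satisfies $v=-e-i\mathcal D(F(\tilde u+v)-F(\tilde u))$. Starting from $t_0$, divide $I$ into $O_L(1)$ intervals on which $\|\tilde u\|_\cX$ is small. On a compact initial part of one such interval, the $\cX$ norm $y$ of $v$ obeys
\[
 y\le\|e\|_\cX+C(L)y_0+\tfrac14y+Cy^{1+q},
\]
provided that the norm $y_0$ of $v$ on the preceding intervals is at most $1$. A continuity argument and induction on the intervals give the assertion.

(d) Convergence in $\cX(I)$ follows from (c). The functions $u_n$ are bounded in $L^\infty\dot H^m$, and $\partial_tu_n$ is bounded in $L^\infty\dot H^{-m}$. Hence $u_n(t_n)\rightharpoonup u(t)$ in $\dot H^m$. The energies converge, and both terms of the energy are weakly lower semicontinuous. So the convergence is strong.
\end{proof}

\section{Critical solutions}\label{sec:critical}
We prove Proposition~\ref{prop:critical} by the method of \cite{KM,KV}. Let $\Lambda(E)$ be the supremum of $\|u\|_{\cX(I)}$ over all intervals $I$ and all solutions on $I$ with energy at most $E$. Put $E_c=\sup\{E:\Lambda(E)<\infty\}$. By Lemma~\ref{lem:local}, $E_c>0$, and Theorem~\ref{thm:main} holds if $E_c=\infty$. Assume that $E_c<\infty$. By a \emph{symmetry} we mean a scaling \eqref{eq:scaling} composed with a spatial translation.

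\begin{lem}\label{lem:PS}
Let $u_n$ be maximal solutions defined at $t=0$, with $\limsup E(u_n)\le E_c$. Suppose that their $\cX$ norms on $\{t\ge0\}$ and on $\{t\le0\}$ both tend to infinity, infinite values being allowed. Then, after symmetries, a subsequence of $u_n(0)$ converges in $\dot H^m$.
\end{lem}

\begin{proof}
We pass to subsequences freely. By Lemma~\ref{lem:local}(a), $\|S(t)u_n(0)\|_{\cX(\R)}>\delta_0$. By \eqref{eq:interp} there are $s_n$ with $\|S(-s_n)u_n(0)\|_{2^*}\ge c>0$. Recall the refined Sobolev inequality of \cite{GMO},
\[
 \|f\|_{2^*}\lesssim\|f\|_{\dot H^m}^{2/2^*}\Big(\sup_KK^{-j/2}\|P_Kf\|_\infty\Big)^{1-2/2^*}.
\]
It shows that, after symmetries, $S(-s_n)u_n(0)$ has a weak limit $\phi\ne0$. If $s_n$ is bounded, then $u_n(0)$ itself has a non-zero weak limit. So we may assume that either $s_n=0$ or $s_n\to\pm\infty$. Let $s_\infty=\lim s_n$. Translate time so that the initial time of $u_n$ becomes $s_n$. Then
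\[
 u_n(s_n)=S(s_n)(\phi+\omega_n),\qquad\omega_n\rightharpoonup0\ \text{ in }\dot H^m .
\]
Let $v$ be the maximal solution with $S(-t)v(t)\to\phi$ as $t\to s_\infty$. Let $v_n$ be the maximal solution with $v_n(s_n)=S(s_n)\omega_n$. Then
\[
 E(u_n)=E(v)+E(v_n)+o(1).
\]
For the kinetic energy this follows from weak convergence. For the potential energy it follows from the Brezis--Lieb lemma \cite{BL} if $s_n=0$, and from $\|S(s_n)\phi\|_{2^*}\to0$ otherwise.

Suppose that $\|\omega_n\|_{\dot H^m}\ge c>0$. Then $E(v)$ and $E(v_n)$ stay below $E_c-c'$ for some $c'>0$. So $v$ and $v_n$ are global and bounded in $\cX(\R)$. The bounds for $v_n$ in $L^\infty\dot H^m$ and for $\partial_tv_n$ in $L^\infty\dot H^{-m}$ give $v_n\to v_\infty$ in $L^1_{\mathrm{loc}}(\R^{1+d})$ and almost everywhere. Here $v_\infty\in\cX(\R)$, and $F(v_n)\rightharpoonup F(v_\infty)$ in $\cY(\R)$. By Lemma~\ref{lem:strichartz} we may pass to the weak limit in Duhamel's formula:
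\[
 v_\infty(t)=-i\int_{s_\infty}^tS(t-s)F(v_\infty(s))\,ds .
\]
By uniqueness, $v_\infty=0$. Hence $v_n\to0$ locally in $L^{a_1}_tL^{r_1}_x$ for all $a_1<a$ and $r_1<r$. We have
\[
 |F(v+v_n)-F(v)-F(v_n)|\lesssim|v||v_n|^q+|v|^q|v_n|.
\]
Approximating $v$ in $\cX$ by bounded functions with compact support, we see that this expression tends to zero in $\cY(\R)$. Also $v(s_n)-S(s_n)\phi\to0$ in $\dot H^m$. Lemma~\ref{lem:local}(c), with $\tilde u=v+v_n$, now bounds $u_n$ in $\cX$. This is a contradiction.

Thus $\omega_n\to0$. If $s_n\to+\infty$, then $\|S(t)(\phi+\omega_n)\|_{\cX([s_n,\infty))}\to0$. By Lemma~\ref{lem:local}(a), the forward norm of $u_n$ is then bounded, which is again a contradiction. The case $s_n\to-\infty$ is the same. So $s_n=0$ and $u_n(0)\to\phi$.
\end{proof}

Let $\cC$ be the set of data of energy $E_c$ whose maximal solution has infinite $\cX$ norm both forward and backward in time. It is invariant under the flow and the symmetries. By Lemma~\ref{lem:local}(b),(c), any limit produced by Lemma~\ref{lem:PS} belongs to $\cC$. The definition of $E_c$ provides, after time translations, a sequence as in that lemma. So $\cC$ is not empty.

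For $f\ne0$, define $N(f)\in(0,\infty)$ by
\[
 \int e^{-|\xi|/N(f)}|\xi|^{2m}|\hat f|^2\,d\xi=\frac12\int|\xi|^{2m}|\hat f|^2\,d\xi .
\]
This function is continuous and translation invariant, and the scaling \eqref{eq:scaling} multiplies it by $\lambda$. By Lemma~\ref{lem:PS}, the set $\cC_1=\{f\in\cC:N(f)=1\}$ is sequentially compact modulo translations. For a solution $u$ with data in $\cC$ we write $N(t)=N(u(t))$.

\begin{lem}\label{lem:global}
Every solution with data in $\cC$ is global. For each $L$ there is $C(L)$ such that, for all these solutions,
\begin{equation}\label{eq:slow}
 N(t)\le C(L)N(t')\qquad\text{whenever }|t-t'|\le LN(t')^{-2m}.
\end{equation}
\end{lem}

\begin{proof}
By compactness and Lemma~\ref{lem:local}(a), solutions with data in $\cC_1$ exist on a common interval $[-c,c]$. So if the lifespan of $u$ has a finite endpoint $T$, then $N(t)\to\infty$ as $t\to T$. By compactness again, $\|P_Ku(t)\|_2\to0$ as $t\to T$, for each $K$. Since $\|P_KF(u)\|_2\lesssim K^m$, Duhamel's formula gives
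\[
 \|P_Ku(t)\|_2\lesssim\min\{|T-t|K^m,K^{-m}\}.
\]
Thus $\|u(t)\|_2\lesssim|T-t|^{1/2}$. Conservation of mass forces $u=0$, which is impossible.

For \eqref{eq:slow} we may assume $t'=0$ and $N(0)=1$. Suppose that $u_n(0)\in\cC_1$, $|t_n|\le L$ and $N_n=N(u_n(t_n))\to\infty$. After translations and passage to a subsequence, $u_n$ converges in $\cX([-L,L+1])$, by Lemma~\ref{lem:local}(d). Hence its $\cX$ norm on $[t_n,t_n+N_n^{-2m}]$ tends to zero. By scaling, this norm is at least the infimum of $\|u\|_{\cX([0,1])}$ over solutions with data in $\cC_1$. That infimum is positive, by compactness and Lemma~\ref{lem:local}(d). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:critical}]
Take a solution with data in $\cC$, and let $n\ge1$. We claim that there is $t_n$ with
\begin{equation}\label{eq:pick}
 N(t)\ge\tfrac12N(t_n)\qquad\text{for }|t-t_n|\le nN(t_n)^{-2m}.
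\end{equation}
Otherwise, starting from $\tau_0=0$, we find times $\tau_k$ with $N(\tau_{k+1})<\frac12N(\tau_k)$ and $|\tau_{k+1}-\tau_k|\le nN(\tau_k)^{-2m}$. Summing a geometric series gives $|\tau_k|\le nN(\tau_k)^{-2m}$. Then \eqref{eq:slow} yields $N(0)\le C(n)N(\tau_k)\le C(n)2^{-k}N(0)$ for all $k$, which is absurd.

Translate $t_n$ to $0$ and apply a symmetry, so that the data lie in $\cC_1$ and converge along a subsequence. Let $u$ be the solution with the limiting data. It is global and non-zero. By \eqref{eq:pick} and Lemma~\ref{lem:local}(d), it satisfies $N(t)\ge\frac12$ for all $t\in\R$.

Write $u(t,x)=N(t)^{j/2}f_t(N(t)x)$ with $f_t\in\cC_1$. Then
\[
 \|S(t-T)u(T)\|_{2^*}=\big\|S\big((t-T)N(T)^{2m}\big)f_T\big\|_{2^*}
\]
and
\[
 \int_{\{|u(t)|\le\eta\}}|u(t)|^{2^*}\le\int\min\{|f_t|,2^{j/2}\eta\}^{2^*}.
\]
Since $\cC_1$ is compact modulo translations, the first expression tends to zero as $T\to\pm\infty$. For the same reason the second tends to zero as $\eta\to0$, uniformly in $t$. So $u$ is non-radiating.
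\end{proof}

\end{document}
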